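# Finite-time collapse for the pressureless Navier–Stokes equations in every dimension $d\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the pressureless Navier–Stokes system with constant viscosities is not globally regular in any dimension $d\ge 2$. Singularities form from the constant density $1$ and smooth, compactly supported velocities. For all smooth radial data we determine the exact limit of the lifespan at large Reynolds number. Radial solutions continue past the singularity, and the density then develops a Dirac mass. We also prove blow-up for non-radial flows on $\mathbb T^d$, $d\ge3$, including $u_0=-A(\sin x_1,\dots,\sin x_d)$ with $A$ large. Finally, in the plane with viscous term $\mu\Delta u$, an arbitrarily small swirl can restore global regularity.

## 1. Introduction

We study the system

$$
\rho_t+\operatorname{div}(\rho u)=0,\qquad \rho(u_t+u\cdot\nabla u)=\mu\Delta u+\mu'\nabla\operatorname{div}u, \tag{1}
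$$

where $\mu>0$ and $\nu:=\mu+\mu'>0$. It is a model of collective behavior and the high Mach number limit of the compressible Navier–Stokes equations. It is also called the compressible Burgers system.

We call data *smooth* if $\rho_0>0$ and $\rho_0-1,\,u_0\in C_c^\infty$. The basic question is whether viscosity alone keeps the density bounded and the solution smooth for all time.

### Previous results

In one dimension the answer is yes (Itaya [9]; see also Boudin [2]).

In higher dimensions, Danchin, Mucha and Tolksdorf [5] proved global well-posedness for densities close to $1$ in $L^\infty$. In dimension three they need a small velocity. In dimension two they allow large velocities if $\nu$ is large and the potential part of $u_0$ is correspondingly small. Wang, Wu and Xu [15] allowed large density variations for $u_0$ small in $\dot B^{1/2}_{2,1}(\mathbb R^3)$. Xu and Zhong [16] allowed vacuum when $\|\rho_0\|_\infty^3\|\sqrt{\rho_0}u_0\|_2^2\|\nabla u_0\|_2^2$ is small. These works leave general large data open. Itoh and Itaya [8] derived a priori estimates aimed at the radial blow-up problem in dimension three.

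Yuen's explicit singular solutions [17] have a velocity linear in $x$, so the viscous term vanishes on them. With a pressure $\rho^\gamma$, implosion is known in dimension three (Merle, Raphaël, Rodnianski and Szeftel [13]). That mechanism rests on self-similar Euler profiles with pressure, and it fails in dimension two [14]. To our knowledge, no blow-up from smooth data in the above sense was known for (1) in any dimension.

### New results

If $(\rho,u)$ solves (1) with viscosities $(\mu/A,\mu'/A)$, then $(\rho,Au)(At,x)$ solves it with viscosities $(\mu,\mu')$. Thus small viscosity is equivalent to large initial velocity.

Data are *radial* if $\rho_0=\rho_0(r)$ and $u_0=v_0(r)x/r$, where $r=|x|$. For such data set

$$
T_*=\inf\Big\{T>0:\ \int_{|x|<R}\rho_0\,(r+Tv_0)\,dx<0\ \text{ for some }R>0\Big\}\in(0,\infty].
$$

**Theorem 1 (blow-up and sharp lifespan).** *Let $d\ge2$ and let the data be smooth and radial on $\mathbb R^d$. The lifespan $T_\nu$ of the smooth solution depends on the viscosities only through $\nu$, and*

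$$
\lim_{\nu\to0}T_\nu=T_*.
$$

*If $T_\nu<\infty$, then on $[0,T_\nu)$ the velocity is bounded by $\|u_0\|_\infty$, while the density is unbounded in every neighborhood of the origin and bounded outside it.*

We have $T_*<\infty$ exactly when some centered ball carries net inward radial momentum. In that case, **for any fixed viscosities, the solution with data $(\rho_0,Au_0)$ blows up for all large $A$**, at time $(T_*+o(1))/A$. This covers $\rho_0\equiv1$ with any nonzero $v_0\le0$. In particular, neither global existence theorem of [5] extends to arbitrary velocities at fixed viscosities.

The time $T_*$ is in general later than the inviscid breakdown time $1/\max(-v_0')$. It is the time at which the center-of-mass rule for sticky particles [3, 6], applied to spherical shells, first brings mass to the origin.

To describe what happens next, put $U=\|u_0\|_\infty$ and $\kappa=\|\nabla u_0\|_\infty$. Smooth radial solutions $u=v\,x/r$ satisfy

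$$
|v|\le U,\qquad v\le\kappa r. \tag{2}
$$

A *punctured solution* is a radial solution of (1) on $\{r>0\}$ with the given data, such that $\rho>0$ is locally Lipschitz, $u$ is $C^1$ in $t$ and $C^2$ in $x$, and (2) holds. Let $M(t)$ be the mass of the particles that have reached the origin by time $t$.

**Theorem 2 (formation of a Dirac mass).** *Take data as in Theorem 1.*

*(a) For every $\nu>0$, the smooth solution extends to a punctured solution for all $t\ge0$. With $u(t,0)=0$, the pair $(\rho\,dx+M(t)\delta_0,\,u)$ solves the conservative form of (1) in distributions on all of $\mathbb R^d$ and satisfies the energy inequality.*

*(b) For every $T>T_*$ there are $\nu_0,M_*>0$ such that every punctured solution on $[0,T]$ with $\nu\le\nu_0$ has $M(T)\ge M_*$.*

Radial symmetry is not necessary for blow-up. Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ and let $G$ be the finite group of signed permutation matrices.

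**Theorem 3 (non-radial blow-up).** *Let $d\ge3$ and $\mu'=0$. Take smooth data on $\mathbb T^d$ with $\rho_0(gx)=\rho_0(x)$ and $u_0(gx)=gu_0(x)$ for $g\in G$. Suppose that $\partial_1u_{0,1}\le-\lambda<0$ on $\{x_1=0\}$. Then the lifespan satisfies $\limsup_{\mu\to0}T_\mu\le1/\lambda$.*

For example, $\rho_0=1$ and $u_0=-A(\sin x_1,\sin x_2,\sin x_3)$ lead to blow-up when $A/\mu$ is large.

**Theorem 4 (swirl prevents collapse).** *Let $d=2$ and $\mu'=0$, and identify $\mathbb R^2$ with $\mathbb C$. Take smooth data $\rho_0(r)$ and $u_0=-z_0(r)x$, with $|z_0|^2\le k\operatorname{Im}z_0$ for some $k>0$. Then the solution is globally smooth for every $\mu>0$.*

Theorem 4 applies to $z_0=\omega_0+i\varepsilon\omega_0^2$ for any real $\omega_0$ and any $\varepsilon>0$. So in this case every radial datum is a $C^\infty$ limit of data with global solutions.

We do not claim uniqueness in Theorem 2(a), or blow-up for an open set of data without symmetry.

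**The main idea.** The compression rate $\omega=-v/r$ solves a Riccati equation with diffusivity $\nu/\rho$. We integrate a bounded concave function of $\omega$ against the mass. When $d\ge2$, viscosity can decrease this integral only at rate $O(\nu)$, however irregular the density becomes. Inertia drives the integral above its a priori bound unless mass is absorbed at the origin.

## 2. Preliminaries

Write $\dot f=D_tf=f_t+u\cdot\nabla f$. We may assume $u_0\not\equiv0$. Besides the maximum principle and Schauder estimates, we use two standard facts.

**(L) Local theory** (see [1, Ch. 10] and [4]). If $\rho_0>0$ and $\rho_0-1,u_0\in H^\infty$, there is a unique maximal solution with $\rho>0$ and $\rho-1,u\in C([0,T_{\max});H^\infty)$. If $T_{\max}<\infty$, then $\nabla u$ is unbounded.

We recall why the last assertion holds. A bound on $\nabla u$ bounds $b=1/\rho$ above and below, and together with the energy it bounds $u$. Write the equations as $\dot b=b\operatorname{div}u$ and $\dot u=bLu$, with $L$ the Lamé operator. The Gagliardo–Nirenberg inequalities give

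$$
\tfrac{d}{dt}\|b-1\|_{H^s}\le C\big(\|b-1\|_{H^s}+\|\nabla u\|_{H^s}\big),\qquad
\|[\partial^{s-1},b]Lu\|_2\le\varepsilon\|\nabla u\|_{H^s}+C_\varepsilon\|b-1\|_{H^s}.
$$

Testing the differentiated velocity equation with $-L\partial^{s-1}u$ and applying Gronwall's lemma bounds all Sobolev norms.

**(P) Interior regularity** [11, Ch. 5]. Suppose $u_t+u\cdot\nabla u=b\Delta u$ in a parabolic cylinder, where $u$, $b$, $1/b$ and $\nabla_xb$ are bounded and $b>0$. Then $u_t$ and $\nabla^2u$ are bounded in $L^q$ on smaller cylinders, for every $q<\infty$, in terms of those bounds. In particular $\nabla u$ is bounded there.

### Radial solutions

By uniqueness, symmetries of the data persist. A radial field $u=v\,x/r=-\omega x$ is curl free, so the momentum equation becomes $\rho\dot u=\nu\Delta u$. Equivalently,

$$
\rho\dot v=\nu\,\partial_r\operatorname{div}u=\nu\mathcal Lv,\qquad \mathcal L=\partial_r^2+\frac{d-1}{r}\partial_r-\frac{d-1}{r^2}, \tag{3}
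$$

or

$$
\dot\omega=\omega^2+\frac\nu\rho\,\mathcal A\omega,\qquad \mathcal A=\partial_r^2+\frac{d+1}{r}\partial_r. \tag{4}
$$

The operator $\mathcal A$ is the radial Laplacian of $\mathbb R^{d+2}$. The function $\omega$ is smooth and even in $r$, and tends to $0$ at infinity. The maximum principle gives $|u|\le U$ and $\omega\ge-\kappa$, which is (2).

Let $X(t,a)$ be the radius at time $t$ of the particle with initial radius $a$. By (2),

$$
|X(t,a)-a|\le Ut,\qquad X(t',a)\le e^{\kappa(t'-t)}X(t,a)\quad(t\le t'). \tag{5}
$$

Put $dm=\rho r^{d-1}dr$ and $m_0(a)=\int_0^a\rho_0s^{d-1}ds$.

For a punctured solution, (2) keeps backward trajectories away from the origin. Hence every point $(t,r)$ with $r>0$ has a label $a>0$, and we set $m(t,r)=m_0(a)$. Then

$$
m_r=\rho r^{d-1},\qquad m_t+vm_r=0,\qquad M(t)=|\mathbb S^{d-1}|\,m(t,0^+).
$$

By (5),

$$
m(t,r)\le m_0(r+Ut),\qquad m(t,r)\le m\big(t',e^{\kappa(t'-t)}r\big)\quad(t\le t'). \tag{6}
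$$

In particular $M$ is nondecreasing. For a smooth solution, $M=0$.

The next lemma is a radial version of a classical one-dimensional computation [10].

**Lemma 5.** *Consider a smooth radial solution. Let $t\le T$ and $a_1\ge0$, and suppose $X(t,a)\ge\varepsilon a$ for all $a>a_1$. Then at time $t$,*

$$
|\log\rho|+|\rho_r|\le C\qquad\text{for } r>X(t,a_1),
$$

*where $C$ depends only on the data, $\nu$, $T$ and $\varepsilon$. The momentum equation is needed only along the trajectories with $a>a_1$.*

*Proof.* Let $\ell(t,a)=\log\rho(t,X(t,a))$. We have $\ell_t=-\operatorname{div}u$ and $\rho X^{d-1}X_a=\rho_0a^{d-1}$. So (3) gives

$$
\nu\ell_{ta}=-\rho_0a^{d-1}\frac{X_{tt}}{X^{d-1}}
=-\rho_0a^{d-1}\Big[\partial_t\Big(\frac{X_t}{X^{d-1}}\Big)+(d-1)\frac{X_t^2}{X^d}\Big]. \tag{7}
$$

By (5), $X$ is comparable to $a$ throughout $[0,t]$. Since $X_t\le\kappa X$,

$$
\int_0^t|X_t|=2\int_0^t(X_t)_++a-X(t,a)\le Ca .
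$$

Hence $\int_0^tX_t^2\le CUa$. Integrating (7) in time yields $|\ell_a|\le C$.

Let $D=2UT+1$. By (5), the quantity

$$
X(t,a+D)-X(t,a)=\int_a^{a+D}\rho_0\,(a'/X)^{d-1}e^{-\ell}\,da'
$$

lies in $[1,2D]$. It is also comparable to $e^{-\ell(t,a)}$, because $|\ell_a|\le C$. Thus $|\ell|\le C$. It follows that $X_a$ is bounded above and below, and $|\rho_r|\le C$. ∎

**Corollary 6.** *Let $T<\infty$.*

*(a) If $T\le T_\nu$ and $X(t,a)\ge\varepsilon a$ for all $a$ and all $t<T$, then $T<T_\nu$.*

*(b) If $\omega(t_0,\cdot)\le W$ with $W>0$, the solution stays smooth on $[t_0,t_0+1/(2W)]$.*

*(c) For $t<\min(T,T_\nu)$ and $r>\delta>0$, we have $|\log\rho|+|\rho_r|\le C(\delta,T,\nu)$.*

*Proof.* For (a), Lemma 5 with $a_1=0$ and (P) bound $\nabla u$, so (L) applies.

For (b), comparison in (4) gives $\omega\le W/(1-W(t-t_0))\le2W$. Radii therefore shrink at most by a factor $e$, and (a) applies with initial time $t_0$.

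For (c), if $X\ge\delta$ then $a\le X+UT\le(1+UT/\delta)X$, so Lemma 5 applies. ∎

If $T_\nu<\infty$, part (a) gives $\inf X/a=0$. The ball of radius $X(t,a)$ has mass at least $ca^d$, so the density is unbounded. With (c) and (2), this proves the last sentence of Theorem 1.

## 3. Collapse

We prove Theorem 2(b). Since smooth solutions have $M=0$, this also gives $\limsup_{\nu\to0}T_\nu\le T_*$. Fix $T>T_*$. All constants in this section are independent of $\nu$ and of the punctured solution.

**Step 1: a contracting frame.** For $t<T$ set

$$
\tau=T-t,\qquad y=r/\tau,\qquad \zeta=\tau^2\omega-\tau .
$$

Then $y\zeta=-(r+\tau v)$, and (4) gives

$$
\dot y=-\frac{y\zeta}{\tau^2},\qquad \dot\zeta=\frac{\zeta^2}{\tau^2}+\frac\nu\rho\,\mathcal A\zeta .
$$

By (2), $\zeta\ge-Z$ and $y\zeta\le V$, where $Z=\kappa T^2+T$ and $V=TU$.

Since $T>T_*$, there is $R$ with $\int_0^Ry\zeta\,dm>0$ at $t=0$. Approximating an indicator function, choose a smooth, nonincreasing, compactly supported $\psi:[0,\infty)\to[0,1]$ such that $\int\psi(y)\,y\zeta\,dm>0$ at $t=0$.

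**Step 2: the functional.** For $0<\varepsilon\le1/(2Z)$ define

$$
F=\frac{\zeta}{1+\varepsilon\zeta},\qquad \chi(y)=(y+2\varepsilon V)\psi(y),\qquad I(t)=\int_{r>0}\chi F\,dm .
$$

Fix $\varepsilon$ so small that $I(0)>0$. We have $|F|\le1/\varepsilon$. By (6), the mass in the support of $\psi(y)$ is bounded uniformly for $t<T$. Hence

$$
|I(t)|\le C_0,\qquad I(t)^2\le C\int\psi F^2\,dm\qquad(t<T). \tag{8}
$$

The function $F$ is concave in $\zeta$, and $F'(\zeta)\zeta^2=F^2$. Therefore

$$
\rho\dot F\ge\tau^{-2}\rho F^2+\nu\mathcal AF .
$$

Since $\chi'\le\psi$ and $0\le y(1+\varepsilon\zeta)\le y+\varepsilon V$, we also have

$$
\tau^2F\dot\chi=-\chi'(y)\,y(1+\varepsilon\zeta)F^2\ge-(y+\varepsilon V)\psi F^2 .
$$

Together these give the key inequality

$$
\rho\,D_t(\chi F)\ \ge\ \varepsilon V\tau^{-2}\rho\,\psi F^2+\nu\chi\,\mathcal AF. \tag{9}
$$

**Step 3: integration.** Let $\phi_\delta(r)=\phi(r/\delta)$, where $\phi$ is smooth and nondecreasing, $\phi=0$ on $[0,1]$, and $\phi=1$ on $[2,\infty)$. Fix $t_1<T$. Multiply (9) by $\phi_\delta r^{d-1}$ and integrate over $r>0$ and over $[0,t]$, with $t\le t_1$. There are two error terms.

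For the viscous term, put $J=\phi_\delta\chi$. Integration by parts gives

$$
\int J\,\mathcal AF\,r^{d-1}dr=\int F\,\big[J_{rr}r^{d-1}+(d-3)J_rr^{d-2}-2(d-2)Jr^{d-3}\big]\,dr .
$$

Derivatives of $\phi_\delta$ contribute $O(\delta^{d-2})$. The last term in brackets is integrable at $0$ if $d\ge3$, and it vanishes if $d=2$. So the integral is bounded by a constant $C(t_1)$, uniformly for $\delta\le1$. This is where $d\ge2$ is used.

The other error is at most $C\int_0^t\int|\dot\phi_\delta|\,dm\,dt'$. Write $|\dot\phi_\delta|=-\dot\phi_\delta+2(\dot\phi_\delta)_+$. We have

$$
-\int\dot\phi_\delta\,dm=\frac d{dt}\int\phi_\delta'\,m\,dr,\qquad (\dot\phi_\delta)_+\le\kappa r\phi_\delta'\le C\,\mathbf 1_{\{r\le2\delta\}} .
$$

By (6), this error is at most $C\,m(T,2e^{\kappa T}\delta)$.

Letting $\delta\to0$ and using (8), we obtain

$$
I(t)\ge I(0)+c\int_0^t\frac{I(t')^2}{(T-t')^2}\,dt'-C(t_1)\nu-C\,M(T)\qquad(t\le t_1), \tag{10}
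$$

where $c>0$ does not depend on $t_1$.

**Step 4: conclusion.** Choose $t_1$ so close to $T$ that

$$
\frac c4\,I(0)^2\int_0^{t_1}\frac{dt}{(T-t)^2}>C_0 .
$$

Suppose that $C(t_1)\nu+CM(T)\le I(0)/2$. Then (10) gives $I\ge I(0)/2$ on $[0,t_1]$. Using (10) again gives $I(t_1)>C_0$, contradicting (8).

Hence $CM(T)\ge I(0)/4$ whenever $C(t_1)\nu\le I(0)/4$. This proves Theorem 2(b). ∎

## 4. No singularity before $T_*$

Fix $T<T_*$. We show that $T_\nu>T$ for small $\nu$, which completes the proof of Theorem 1. We work with the smooth solution for $t<\min(T,T_\nu)$. Constants are again independent of $\nu$.

Choose $T_1\in(T,T_*)$ and $\gamma\in(1,T_1/T)$. In this section set

$$
\lambda(t)=\frac1{T_1-\gamma t},\qquad \Lambda(t)=\int_0^t\lambda,\qquad \xi=v+\lambda r,\qquad y=e^{\Lambda}r .
$$

Since $\mathcal Lr=0$ and $\lambda'=\gamma\lambda^2$,

$$
\dot y=e^\Lambda\xi,\qquad \dot\xi=\frac\nu\rho\,\mathcal L\xi+\lambda\xi+(\gamma-1)\lambda^2r .
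$$

Let $h_1$ be smooth and nondecreasing, with $h_1(s)=s$ on $[0,1]$ and $h_1=2$ on $[3,\infty)$. For $\eta>0$ put $h(y)=h_1(y/\eta)$ and $H(y)=\int_0^yh$. Define

$$
K(t,r)=\int_0^r\xi\,h(y)\,dm,\qquad B(t,r)=\int_0^rH(y)\,dm .
$$

Then $\dot B=e^\Lambda K$. We will show that $K\ge0$.

**Initial sign.** For $T_2\in(T_1,T_*)$, the definition of $T_*$ gives $\int_0^r(v_0+s/T_2)\,dm(s)\ge0$ for all $r$. Hence $\int_0^r\xi\,dm\ge cr^{d+1}$ at $t=0$. Letting $r\to0$ shows that $\xi_r(0,0)>0$, so $\xi(0,\cdot)>0$ on some interval $(0,r_1]$.

Thus $K(0,r)\ge0$ for $r\le r_1$. For $r\ge r_1$ we have $K(0,r)\ge2cr_1^{d+1}-C\eta^{d+1}$. Fix $\eta$ so small that $K(0,\cdot)\ge0$.

**A differential inequality.** We use $h'\ge0$, the bound $H(y)\le yh(y)$, and Green's formula for $\mathcal L$. They give

$$
\dot K\ge\lambda K+cB+\nu r^{d-1}\big(h\,\xi_r-\xi\,\partial_rh\big)+\nu\int_0^r\xi\,(\mathcal Lh)\,s^{d-1}ds. \tag{11}
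$$

Here $\mathcal Lh=0$ where $y\le\eta$. So for $r\le UT_1$, the last term is at least $-C\nu\mathbf 1_{\{y>\eta\}}$.

By (5), every point with $y>\eta$ has label larger than $a_0=\eta e^{-\Lambda(T)-\kappa T}$. Put $b=B(0,a_0)>0$, and assume $\nu\le cb/(2C)$. Suppose that

$$
B(t,X(t,a_0))\ge b/2\qquad\text{on }[0,t_0]. \tag{12}
$$

As $B$ is nonnegative and increasing in $r$, we then have $cB-C\nu\mathbf 1_{\{y>\eta\}}\ge0$ on this time interval.

**Minimum principle.** Suppose $K$ takes a negative value for some $t\le t_0$. For $r>UT_1$ we have $\xi>0$, so $K_r>0$ there. Hence $e^{-\Lambda-t}K$ attains a negative minimum over $[0,t_0]\times[0,\infty)$, at a point with $t>0$ and $0<r\le UT_1$.

At this point $K_r=0$ and $K_{rr}\ge0$, so $\xi=0$ and $\xi_r\ge0$. Then (11) gives $\dot K\ge\lambda K$. But minimality gives $\dot K=K_t\le(\lambda+1)K<\lambda K$, a contradiction.

Thus $K\ge0$ on $[0,t_0]$, and $B$ is nondecreasing along trajectories. This improves $b/2$ to $b$ in (12). By continuity, these conclusions hold for all $t<\min(T,T_\nu)$.

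**Conclusion.** For $a\le\eta$,

$$
H\big(e^\Lambda X(t,a)\big)\,m_0(a)\ge B(t,X(t,a))\ge B(0,a)\ge ca^2m_0(a).
$$

Since $H(y)\le Cy^2$, we get $X(t,a)\ge ca$. For $a\ge\eta$, we have $X(t,a)\ge\max\{X(t,\eta),\,a-UT\}\ge ca$. Corollary 6(a) now gives $\min(T,T_\nu)<T_\nu$, that is, $T_\nu>T$. ∎

## 5. Continuation past the singularity

We prove Theorem 2(a). Fix $\nu$ and assume $T_\nu<\infty$. Choose $t_n\uparrow T_\nu$ and $\delta_n\downarrow0$.

**Approximation.** Follow the smooth solution up to time $t_n$. At each time $t_n+j\delta_n/(2U)$, $j=0,1,\dots$, replace $u$ by $\phi_{\delta_n}u$, keep $\rho$, and restart (1).

The replacement preserves (2), does not increase the energy, and enforces $\omega\le U/\delta_n$. By Corollary 6(b), the solution stays smooth until the next replacement. We obtain pairs $(\rho_n,u_n)$ defined for all $t\ge0$. They satisfy (2) and the continuity equation everywhere, the momentum equation classically for $r>2\delta_n$, and

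$$
\frac12\int\rho_n|u_n|^2(t)\,dx+\nu\int_0^t\|\nabla u_n\|_2^2\le\frac12\int\rho_0|u_0|^2dx. \tag{13}
$$

**Compactness.** Fix $T$ and $\delta>0$. By (5), a particle located in $\{r>\delta\}$ at a time $t\le T$ has always been in $\{r>e^{-\kappa T}\delta\}$. For large $n$ it has therefore never met the replacement region. As in Corollary 6(c), Lemma 5 bounds $\log\rho_n$ and $\nabla\rho_n$ on $[0,T]\times\{r>\delta\}$, uniformly in $n$.

Locally away from the origin, (P) then bounds $\nabla u_n$, and the continuity equation bounds $\partial_t\rho_n$. Schauder estimates bound $\partial_tu_n$ and $\nabla^2u_n$ in Hölder norms. Near $t=0$ all the approximations coincide.

A subsequence therefore converges to a global punctured solution $(\rho,u)$, which equals the smooth solution for $t<T_\nu$. Inequality (13) passes to the limit. Backward trajectories converge, so $m_n\to m$ for $r>0$. Consequently, for every $t$,

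$$
\rho_n(t)\,dx\rightharpoonup\rho(t)\,dx+M(t)\delta_0 .
$$

**The equations at the origin.** By averaging over $O(d)$, it suffices to use radial test functions.

For a radial scalar $\varphi$ we have $|\nabla\varphi|\le Cr$. So $u_n\cdot\nabla\varphi\to u\cdot\nabla\varphi$ uniformly, and the continuity equation passes to the limit.

For a radial vector field $\varphi$ we have $|\varphi|\le Cr$. So $\nabla(\phi_\delta\varphi)$ is bounded uniformly in $\delta$. Test the momentum equation for $(\rho,u)$ with $\phi_\delta\varphi$ and let $\delta\to0$. Dominated convergence applies because $\rho\in L^1_{\rm loc}$, $u\in L^\infty$ and $\nabla u\in L^2$. The atom contributes nothing, since its velocity is zero. ∎

## 6. Non-radial blow-up

We prove Theorem 3, viewing the solution as periodic on $\mathbb R^d$. The maximum principle again gives $|u|\le U$.

Fix $1/\lambda<T<T'$, and suppose that $T_\mu>T'$ along a sequence $\mu\to0$. We show that such solutions cannot concentrate mass at the origin, and then that they must. Constants do not depend on $\mu$.

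### 6.1. The velocity lies near a cone

Put $y_j(x)=x_j-x_{j+1}$, with $x_{d+1}=0$, and $\varpi_j=e_1+\dots+e_j$. Then $x=\sum_jy_j\varpi_j$. The cone

$$
\mathcal C=\{y_1,\dots,y_d\ge0\}
$$

is a fundamental domain for $G$, and the reflection in each wall $\{y_j=0\}$ belongs to $G$. We claim that

$$
w:=\kappa x-u(t,x)\in\mathcal C\qquad\text{for }x\in\mathcal C. \tag{14}
$$

By symmetry, $f=y_j(w)$ vanishes on the hyperplane $\{y_j(x)=0\}$. In the half-space $\{y_j(x)>0\}$ it is bounded below, is initially nonnegative, and satisfies

$$
\dot f+\kappa f-\frac\mu\rho\Delta f=\kappa^2y_j(x)\ge0 .
$$

The maximum principle gives $f\ge0$, proving (14).

### 6.2. A multiplier adapted to the cone

**Lemma 7.** *Let $p=1/4$. There is a $G$-equivariant vector field $\Psi$, locally Lipschitz on $\mathbb R^d\setminus\{0\}$ and homogeneous of degree $-p$, such that*

$$
w\cdot\Psi\ge c|w|\,r^{-p},\qquad -w\cdot(w\cdot\nabla)\Psi\ge c|w|^2r^{-1-p}
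$$

*for all $x$ in the interior of $\mathcal C$ and all $w\in\mathcal C$.*

*Proof.* Let $\varepsilon=p/d$, $0<\delta<1$ and $\bar y=\sum_jy_j$. On $\mathcal C\setminus\{0\}$ set

$$
Y_j=y_j(y_j+\delta\bar y)^{\varepsilon-1},\qquad S=\sum_jY_j,\qquad \Psi=S^{-d-1}\sum_jY_j\varpi_j .
$$

This field is smooth up to the walls and has degree $-d\varepsilon=-p$. If $x$ lies in a wall, so does $\Psi(x)$. The stabilizer of $x$ is generated by the reflections in the walls through $x$, so it fixes $\Psi(x)$. Thus $\Psi$ has an equivariant, locally Lipschitz extension.

The numbers $g_{jk}=\varpi_j\cdot\varpi_k$ lie in $[1,d]$. This gives the first inequality. It also shows that $\Psi_k:=\Psi\cdot\varpi_k$ satisfies

$$
S^{d+1}\frac{\partial\Psi_k}{\partial Y_i}=g_{ik}-(d+1)\sum_jg_{jk}\frac{Y_j}{S}\in[-d(d+1),\,-1].
$$

Next, $\partial Y_j/\partial y_l=\mathbf 1_{\{j=l\}}D_j-E_j$, where

$$
D_j=(\varepsilon y_j+\delta\bar y)(y_j+\delta\bar y)^{\varepsilon-2}\ge\tfrac\varepsilon2\,\bar y^{\varepsilon-1},\qquad
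0\le E_j=(1-\varepsilon)\delta y_j(y_j+\delta\bar y)^{\varepsilon-2}\le\delta^\varepsilon\bar y^{\varepsilon-1}.
$$

For small $\delta$, the chain rule therefore gives

$$
\frac{\partial\Psi_k}{\partial y_l}\le S^{-d-1}\bar y^{\varepsilon-1}\Big(-\frac\varepsilon2+d^2(d+1)\delta^\varepsilon\Big)\le-c\,r^{-1-p}
$$

for all $k,l$. If $w=\sum_kw_k\varpi_k$ with $w_k\ge0$, then $w\cdot(w\cdot\nabla)\Psi=\sum_{k,l}w_kw_l\,\partial\Psi_k/\partial y_l$. The second inequality follows. ∎

### 6.3. Smooth solutions cannot concentrate

We use $\Psi$ as a Morawetz-type multiplier. Let $\chi_R=1-\phi_R(r)$ with $R\le1$, and put

$$
I=-\int\rho\,\chi_R\,u\cdot\Psi\,dx,\qquad Q=\int\rho\,\chi_R\,|u|^2r^{-1-p}dx .
$$

Conservation of mass gives $I^2\le CR^{1-p}Q$. Since $|u_0|\le\kappa r$, we also have $|I(0)|\le CR^{1-p}$.

Because $2(1+p)<d$, the field $\chi_R\Psi$ is bounded in $H^1$ uniformly for $R\le1$. Testing the momentum equation with it gives

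$$
I'=-\int\rho\chi_R\,u\cdot(u\cdot\nabla)\Psi+\int\rho\,\frac{\phi_R'}{r}(u\cdot\Psi)(u\cdot x)+\mu\int\nabla u:\nabla(\chi_R\Psi).
$$

By symmetry it suffices to estimate the first two integrands in $\mathcal C$, where $u=\kappa x-w$ and (14) holds.

For the first, Lemma 7 and Young's inequality give

$$
-u\cdot(u\cdot\nabla)\Psi\ge c|u|^2r^{-1-p}-Cr^{1-p}.
$$

For the second, note that $w\cdot x\ge c|w|r$. If $|w|\ge C_1r$ with $C_1$ large, then $u\cdot\Psi$ and $u\cdot x$ are both negative, so the integrand is nonnegative. Otherwise it is at least $-C\rho R^{1-p}$. Hence

$$
I'\ge cQ-CR^{1-p}-C\mu\|\nabla u\|_2 .
$$

Multiply by $(T'-t)^2$ and integrate by parts over $[0,T']$. The energy identity gives $\mu\int_0^{T'}\|\nabla u\|_2\,dt\le C\sqrt\mu$. Moreover,

$$
2(T'-t)|I|\le\tfrac c2(T'-t)^2Q+CR^{1-p}.
$$

We conclude that $\int_0^TQ\,dt\le C(R^{1-p}+\sqrt\mu)$.

Let $n\ge1$ and $\mu\le4^{-n}$. Multiply this bound by $R^{p-1}$ and sum over $R=2^{-j}$, $0\le j<n$. This gives

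$$
\int_0^T\!\!\int_{2^{-n}<r<1}\rho\,\frac{|u|^2}{r^2}\,dx\,dt\le Cn .
$$

Now test the continuity equation with $\min\{\log_+(1/r),\,n\log2\}$. By Cauchy–Schwarz, $n\int_{r<2^{-n}}\rho(t)\,dx\le C+C\sqrt n$. Therefore

$$
\int_{r<2^{-n}}\rho(t,x)\,dx\le\frac{C}{\sqrt n}\qquad(t\le T,\ \mu\le4^{-n}). \tag{15}
$$

### 6.4. The solutions must concentrate

Let $\tau=T-t$, $\xi=x_1+\tau u_1$ and $s=Tx_1/\tau$. Then

$$
\rho\dot\xi=\mu\Delta\xi,\qquad \dot s=T\xi/\tau^2 .
$$

Since $\lambda T>1$, there is $b\in(0,1)$ such that $\xi\le0$ initially for $0\le x_1\le3b$. Let $\beta(s)$ be smooth and nonincreasing, equal to $1$ for $s\le2b$ and to $0$ for $s\ge3b$.

By symmetry $u_1=0$ on $\{x_1=0\}$ and $\{x_1=\pi\}$, so the slab $\Omega=\{0<x_1<\pi\}\subset\mathbb T^d$ is invariant under the flow. We have $\xi=0$ on $\{x_1=0\}$, $\beta(s)=0$ near $\{x_1=\pi\}$, and $\xi_+^2\beta'(s)\dot s\le0$. Hence, for $t\le t_1<T$,

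$$
\frac d{dt}\int_\Omega\rho\,\xi_+^2\beta(s)\,dx\le\mu\int_\Omega\xi_+^2\,\partial_1^2[\beta(s)]\,dx\le C(t_1)\mu .
$$

The integral on the left vanishes at $t=0$.

A particle that starts in $\{0<x_1<b\}$ and has $s\ge2b$ at time $t_1$ must cross the interval $b\le s\le2b$. By Cauchy–Schwarz, it satisfies $\int_0^{t_1}\xi_+^2\beta\,dt\ge c(t_1)>0$. Such particles therefore have total mass at most $C(t_1)\mu$.

Let $M_b>0$ be the initial mass of the cube $(-b,b)^d$. Applying the same argument in each coordinate direction, we get

$$
\int_{\max_i|x_i|\le2b(T-t_1)/T}\rho(t_1,x)\,dx\ge M_b-C(t_1)\mu. \tag{16}
$$

Choose $n$ so that the right side of (15) is less than $M_b/2$. Then choose $t_1$ so that the cube in (16) lies in $\{r<2^{-n}\}$. For small $\mu$, (15) and (16) contradict each other. Since $T'>1/\lambda$ was arbitrary, Theorem 3 follows. ∎

## 7. Swirl prevents collapse

We prove Theorem 4. The invariant disc below appears for the complex quadratic heat equation in [7]. The stabilizing effect of rotation on inviscid pressureless flow goes back to Liu and Tadmor [12].

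By rotation equivariance, $u=-z(t,r)x$ with $z=\omega+i\sigma$. As in (4),

$$
\dot z=z^2+\frac\mu\rho\,\mathcal Az .
$$

The function $g=|z|^2-k\sigma$ therefore satisfies

$$
\dot g=2\omega g+\frac\mu\rho\big(\mathcal Ag-2|z_r|^2\big).
$$

It is initially nonpositive and tends to $0$ at infinity. So $g\le0$, and hence $|z|\le k$, throughout the lifespan. It follows that

$$
e^{-kt}a\le X(t,a)\le e^{kt}a .
$$

We also have $|u|\le U$, so (2) holds with $k$ in place of $\kappa$.

The radial momentum equation is now $\rho(X_{tt}-\sigma^2X)=\mu\,\partial_r\operatorname{div}u$. This adds the term $\rho_0a\sigma^2$ to the right side of (7). That term is bounded on bounded time intervals, because $|\sigma|\le k$ and $X|\sigma|\le U$. The proofs of Lemma 5 and Corollary 6(a) then apply without further change, so the lifespan is infinite. ∎
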